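# Medians, Thresholds, and Gaussians Without a Trusted Curator

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a trusted curator, approximate differential privacy makes precision almost free. A median over a domain of size $N$ takes $\tilde\Theta(\log^* N)$ samples, and a Gaussian can be learned with no prior bound on its parameters. Under local privacy a median takes $\Theta(\log N)$ samples. For the pan-private and robust shuffle models, which lie between these extremes, the best known bounds left essentially this entire gap open.

We close the gap. Pan-private medians, interior points, and threshold learning all have sample complexity $\tilde\Theta(\log\log N)$. Medians in the robust shuffle model with $r$ rounds have sample complexity $\tilde\Theta((\log N)^{1/(2r-1)})$ for every constant $r$. We also show that no pan-private algorithm learns unbounded Gaussians, even in one dimension. The lower bounds use the hybrid argument of Cheu and Ullman, with a reference distribution that moves as the stream is read.

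## 1 Introduction

Finding a median is one of the most studied problems in differential privacy [DMNS06]. Over an ordered domain of size $N$, pure differential privacy requires $\Theta(\log N)$ samples. A long line of work showed that under $(\varepsilon,\delta)$-differential privacy the answer is $\tilde\Theta(\log^* N)$, and that the same holds for learning thresholds [BNS13, BNSV15, ALMM19, KLMNS20, CLNSS23]. Similarly, Gaussians can be learned with a number of samples that depends on neither their range nor their condition number [KV18, KMSSU22, KMV22, AL22].

These algorithms are designed for the *central model*, where a curator holds all the raw data and can compare records with one another. In the *local model*, where each user randomizes their own record, a median costs $\Theta(\log N)$ samples [ABGIP25]. Two well-known models lie in between:

- In the *pan-private model* [DNPRY10, AJM20], an algorithm reads the records as a stream. An attacker sees the output and the memory at one point in time.
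- In the *shuffle model* [CSUZZ19, EFMRTT19], users send messages through an anonymous channel. As in [BCJM20, CU21], we require *robustness*: privacy must hold when only a third of the users follow the protocol.

Both models can compute histograms with error independent of the domain size [BC20], and such histograms are a basic ingredient of the central algorithms. One might therefore hope that the $\log^* N$ bound carries over. To our knowledge, no lower bound beyond the central $\Omega(\log^* N)$ was known in either model, and no upper bound below $\log N$. We determine the answer:

> *Without a trusted curator, the cost of a median is governed by adaptivity. It is $\log N$ with one round of shuffling, and it falls to $\log\log N$, but no further, as adaptivity grows.*

### 1.1 Results

Accuracy is measured on i.i.d. samples, and privacy must hold for all datasets. In this section $\varepsilon=1$ and $\delta=n^{-2}$, and $\tilde\Theta(T)$ hides factors polylogarithmic in $T$.

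**Medians and Thresholds.** An approximate median is a point with probability at least $0.4$ on each side. The easier *interior point* problem asks for any point between the extremes of the support.

**Theorem 1.1 (Informal).** *In the pan-private model, finding an approximate median, finding an interior point, and learning thresholds each have sample complexity $\tilde\Theta(\log\log N)$. The lower bound also covers improper learners.*

**Rounds of Shuffling.** An $r$-round shuffle protocol queries $r$ disjoint batches of users in sequence.

**Theorem 1.2 (Informal).** *For every constant $r$, the sample complexity of approximate medians in the $r$-round robust shuffle model is $\tilde\Theta((\log N)^{1/(2r-1)})$. With no limit on $r$ it is $\tilde\Theta(\log\log N)$.*

The lower bound assumes that each batch has at least $18\ln(20r)$ users, which is a constant when $r$ is. The theorem shows that every additional round gives a polynomial saving. It also shows that one-round protocols need exponentially more samples than pan-private algorithms.

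| Model | Previous bounds | This work |
|---|---|---|
| Local, sequential | $\Theta(\log N)$ [ABGIP25] | |
| Robust shuffle, one round | $\Omega(\log^*N)$; $\mathrm{polylog}\,N$ [GGKPV21] | $\tilde\Theta(\log N)$ |
| Robust shuffle, $r$ rounds | $\Omega(\log^*N)$; $\tilde O(\log N)$ for large $r$ [ABGIP25] | $\tilde\Theta((\log N)^{1/(2r-1)})$ |
| Pan-private | $\Omega(\log^*N)$; $O(\log N)$ | $\tilde\Theta(\log\log N)$ |
| Central | $\tilde\Theta(\log^*N)$ [BNSV15, CLNSS23] | |

*Table 1: Sample complexity of approximate medians. The new bounds are Theorems 4.2, 4.3, and 7.1.*

**Gaussians.** The same method rules out estimation without prior bounds.

**Theorem 1.3 (Informal).** *Pan-privately estimating the mean of $N(\mu,\sigma^2)$ to within $\sigma$, given that $|\mu|\le R$ and $1\le\sigma\le R$, has sample complexity $\tilde\Theta(\log\log R)$. Pan-privately learning a centered three-dimensional Gaussian with condition number $\kappa$ requires $\tilde\Omega(\log\kappa)$ samples.*

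Our lower bounds hold for all $\varepsilon\le1$ and $\delta\le 1/(100n)$. We do not determine the exact dependence on $\varepsilon$ and $\delta$, and our protocols make no attempt to save communication.

### 1.2 Techniques

Our starting point is the argument of Cheu and Ullman [CU21]. They replace the real samples by samples from a fixed reference distribution, one at a time. When the prefix of the stream comes from the reference, the map from the next sample to the next state is a local randomizer that knows nothing about the real distribution. Each replacement therefore costs only what one locally private message can reveal.

In their high-dimensional problems, the algorithm learns almost nothing. In ours it makes real progress, since it can binary search for the *scale* of the data. We therefore let the reference move. Sample $i$ is replaced by a draw from a distribution $\mathbf U_i$ that knows slightly more about the real distribution than $\mathbf U_{i-1}$ does.

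Consider a distribution that is uniform on a random dyadic interval, at one of $L=\log N$ scales. As the scale shrinks, these distributions form a martingale, so the expectation of a bounded test function has bounded quadratic variation. If we split the possible scales into $K$ windows, the test changes by about $1/\sqrt K$ across a typical window. Taking $K\approx n^2$ makes this negligible even when summed over all $n$ samples. We reveal the correct window, move the reference to its coarsest scale, and repeat. Each sample narrows the range of scales by a factor of $K$, so $K^n\gtrsim L$.

In the shuffle model, all users in a round can share one reference, so a whole round narrows the range by only a factor of about $n^2$. The last round is weaker still, because it must decide on which side of a point the mass lies. Boundedness of the discrete Hilbert transform shows that it can handle only about $n$ scales. Together these give $n^{2(r-1)}\cdot n\gtrsim L$, and our algorithm meets both limits.

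### 1.3 Related Work

**Lower Bounds in Intermediate Models.** The hybrid argument, and the view of the state as a local randomizer, are from [CU21]. Using dummy users to supply the noise in a shuffle protocol is due to Balcer, Cheu, Joseph, and Mao [BCJM20]. Later applications include distribution-free parity learning [NY21] and sparse linear models [ZTDMW26]. Those bounds grow with the dimension, whereas ours hold in at most three dimensions. Robustness cannot simply be dropped, since one round of shuffling can otherwise evaluate any function securely [HIKR23, BEGI25]. Our multi-round model is the sequential one of [CJMP22]. Protocols that return to the same users can run general secure computation under an honest majority [BHNS20].

**Private Medians.** The central algorithms recurse on the length of a common prefix [BNS13, BNSV15]. Our binary search over prefix lengths is in the spirit of these algorithms and of x-fast tries [Wil83]. We also use one-sided histogram noise [BC20], negative binomial noise [GKMP20], and the tree mechanism [DNPR10, CSS11].

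**Related Arguments.** Our nested windows resemble round elimination in communication complexity [MNSW98] and the lower bound for continual observation in [CLNSS24]. The Hilbert kernel is the classical witness that triangular matrices have large factorization norm [KP70], and that norm governs non-interactive local privacy [ENU20].

## 2 Preliminaries

### 2.1 Notational Conventions

For a distribution $\mathbf P$ and a real function $g$, let $g(\mathbf P)=\mathbb E_{x\sim\mathbf P}\,g(x)$. For a randomized algorithm $f$, let $f(\mathbf P)$ be its output distribution on an input drawn from $\mathbf P$. All spaces are standard Borel, and $0<\varepsilon\le1$ throughout.

We write $[N]=\{0,\dots,N-1\}$, where $N=2^L$ and $L\ge2$. We identify $[N]$ with the leaves of a binary tree. A *node at level $t$* is then a dyadic interval of length $2^{L-t}$.

### 2.2 The Pan-Private Model

An algorithm $f$ is *$(\varepsilon,\delta)$-differentially private* if $\Pr[f(\vec x)\in T]\le e^\varepsilon\Pr[f(\vec x')\in T]+\delta$ for all events $T$ and all inputs that differ in one record. When the input is a single record, we call $f$ an *$(\varepsilon,\delta)$-randomizer*.

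**Definition 2.1 ([DNPRY10, AJM20]).** An online algorithm computes its state $S_i$ from $S_{i-1}$, the record $x_i$, and fresh randomness. It computes its output from $S_n$. It is *$(\varepsilon,\delta)$-pan-private* if, for every $t$, the pair consisting of $S_t$ and the output is $(\varepsilon,\delta)$-differentially private.

We write $M(\mathbf P_1,\dots,\mathbf P_n)$ for the output distribution when the $x_i\sim\mathbf P_i$ are independent.

### 2.3 The Shuffle Model

**Definition 2.2 (Following [BCJM20, CJMP22]).** An *$r$-round shuffle protocol* splits its $n$ users into batches of fixed sizes $n_1,\dots,n_r$. The transcript begins with public randomness. In round $j$, the transcript determines a randomized map from a record to a list of messages. Each user in batch $j$ applies this map, and all their messages are randomly permuted and appended to the transcript. The output is computed from the final transcript.

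The protocol is *$(\varepsilon,\delta)$-robustly private* if, for every round $j$ and every preceding transcript, the permuted messages of any set of at least $n_j/3$ users in the batch are $(\varepsilon,\delta)$-differentially private.

We write $\Pi(\mathbf P_1;\dots;\mathbf P_r)$ for the output distribution when batch $j$ is drawn i.i.d. from $\mathbf P_j$.

## 3 Main Lower Bound

The following notion takes the place of the fixed reference distribution in [CU21].

**Definition 3.1 (Tracking).** Let $\Xi_1,\dots,\Xi_m$ be random variables, called *stages*. Let $\mathbf Q,\mathbf U_1,\dots,\mathbf U_m$ be random distributions over $\mathcal X$, where $\mathbf U_i$ is determined by $\Xi_1,\dots,\Xi_i$. The sequence $(\mathbf U_i)$ *tracks $\mathbf Q$ with errors $\beta_1,\dots,\beta_m$* if, for every $i$, every value of $\Xi_{<i}$, and every $g:\mathcal X\to[-1,1]$,
$$\mathbb E\big[\,|g(\mathbf Q)-g(\mathbf U_i)|\;\big|\;\Xi_{<i}\big]\le\beta_i .$$

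In the next two theorems, total variation distance is computed with $\mathbf Q$ and the stages fixed, and is then averaged over them.

**Theorem 3.2.** *If $M$ is $(\varepsilon,\delta)$-pan-private and $\mathbf U_1,\dots,\mathbf U_n$ tracks $\mathbf Q$ with errors $\beta_i$, then*
$$\mathbb E\,d_{TV}\big(M(\mathbf Q,\dots,\mathbf Q),\,M(\mathbf U_1,\dots,\mathbf U_n)\big)\le\sum_{i=1}^n(\varepsilon\beta_i+2\delta).$$

For the shuffle model, fix any distribution $\mathbf E$ and write $\bar{\mathbf P}=\frac12\mathbf P+\frac12\mathbf E$.

**Theorem 3.3.** *If $\Pi$ is an $(\varepsilon,\delta)$-robustly private $r$-round protocol and $\mathbf U_1,\dots,\mathbf U_r$ tracks $\mathbf Q$ with errors $\beta_j$, then*
$$\mathbb E\,d_{TV}\big(\Pi(\bar{\mathbf Q};\dots;\bar{\mathbf Q}),\,\Pi(\bar{\mathbf U}_1;\dots;\bar{\mathbf U}_r)\big)\le\sum_{j=1}^r\Big(n_j(\varepsilon\beta_j+2\delta)+e^{-n_j/18}\Big).$$

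Both theorems rest on a bound for one sample. It combines familiar ideas from local privacy [DJW13, CU21].

**Lemma 3.4.** *Let $f$ be an $(\varepsilon,\delta)$-randomizer. Let $(\mathbf Q,\mathbf U)$ be a random pair of distributions with $\mathbb E|g(\mathbf Q)-g(\mathbf U)|\le\beta$ for every $g:\mathcal X\to[-1,1]$. Then $\mathbb E\,d_{TV}(f(\mathbf Q),f(\mathbf U))\le\varepsilon\beta+2\delta$.*

*Proof.* Fix any $x_0$ and let $\nu=f(x_0)$. Let $h_x$ be the density with respect to $\nu$ of the absolutely continuous part of $f(x)$, clipped to $[e^{-\varepsilon},e^\varepsilon]$. By privacy, $f(x)$ exceeds $e^\varepsilon\nu$ by total mass at most $\delta$, and falls short of $e^{-\varepsilon}\nu$ by total mass at most $\delta$. Hence $\|f(x)-h_x\nu\|_1\le2\delta$.

For each output $s$, the function $g_s(x)=(h_x(s)-1)/(2\varepsilon)$ takes values in $[-1,1]$. By the triangle inequality,
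$$d_{TV}(f(\mathbf Q),f(\mathbf U))\le2\delta+\varepsilon\int|g_s(\mathbf Q)-g_s(\mathbf U)|\,d\nu(s).$$
Taking expectations gives the lemma. ∎

*Proof of Theorem 3.2.* Let $\mathbf H_i=M(\mathbf U_1,\dots,\mathbf U_i,\mathbf Q,\dots,\mathbf Q)$. Define $f_i(x)$ by drawing $i-1$ records from $\mathbf U_1,\dots,\mathbf U_{i-1}$, running $M$ on these records followed by $x$, and returning $S_i$. Pan-privacy makes $f_i$ an $(\varepsilon,\delta)$-randomizer, and $f_i$ is determined by $\Xi_{<i}$.

The hybrids $\mathbf H_{i-1}$ and $\mathbf H_i$ are obtained from $f_i(\mathbf Q)$ and $f_i(\mathbf U_i)$ by the same post-processing, which finishes the stream with samples from $\mathbf Q$. Applying Lemma 3.4 conditionally on $\Xi_{<i}$ gives
$$\mathbb E\,d_{TV}(\mathbf H_{i-1},\mathbf H_i)\le\mathbb E\,d_{TV}(f_i(\mathbf Q),f_i(\mathbf U_i))\le\varepsilon\beta_i+2\delta.$$
Now sum over $i$. ∎

*Proof of Theorem 3.3.* Let hybrid $j$ use $\bar{\mathbf U}_1,\dots,\bar{\mathbf U}_j$ in the first $j$ rounds and $\bar{\mathbf Q}$ afterwards. Hybrids $j-1$ and $j$ behave identically after round $j$, so it suffices to compare their transcripts at the end of that round.

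In both hybrids, generate batch $j$ by tossing a fair coin for each user. The coin decides whether the user is a *dummy*, whose record is drawn from $\mathbf E$. By Hoeffding's inequality, there are fewer than $n_j/3$ dummies with probability at most $e^{-n_j/18}$. Fix any other outcome of the coins.

Let $f(x)$ run rounds $1,\dots,j-1$ on $\bar{\mathbf U}_1,\dots,\bar{\mathbf U}_{j-1}$. It returns their transcript, together with the permuted round-$j$ messages of the dummies and of one more user holding $x$. By robustness, $f$ is an $(\varepsilon,\delta)$-randomizer. It is determined by $\Xi_{<j}$ and the coins.

Switch the non-dummy users from $\mathbf Q$ to $\mathbf U_j$ one at a time. In each switch, the transcript is obtained from $f(\mathbf Q)$ or $f(\mathbf U_j)$ by adding the messages of the remaining users and permuting again. By Lemma 3.4, each switch costs at most $\varepsilon\beta_j+2\delta$ in expectation. Summing over users and rounds finishes the proof. ∎

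### 3.1 Tracking a Martingale

Fix positive integers $K,\Delta$ and an integer $m\ge0$, and let $T=K^m\Delta$. Let $V_0,\dots,V_T$ be a random process with $V_0$ fixed, and let $\mathbf P_t$ be a distribution determined by $V_{\le t}$. Suppose that $g(\mathbf P_t)$ is a martingale with respect to this process for every bounded $g$.

Independently of the process, choose nested *windows* $I_i=[a_i,b_i]$. Start with $I_0=[0,T]$. Then split $I_{i-1}$ into $K$ consecutive windows of equal length, and let $I_i$ be a uniformly random one. Write $[a,b]=I_m$, so that $b=a+\Delta$. Define
$$\Xi_i=(I_i,V_{\le a_i}),\qquad \mathbf U_i=\mathbf P_{a_i}.$$
Call a random distribution $\mathbf Q$ *admissible* if, conditioned on any value of $\Xi_{\le m}$, we have $\mathbb E|g(\mathbf Q)-c|\le2\,\mathbb E|g(\mathbf P_b)-c|$ for every bounded $g$ and every real $c$. In particular, $\mathbf P_b$ is admissible.

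**Lemma 3.5.** *The sequence $\mathbf U_1,\dots,\mathbf U_m$ tracks every admissible $\mathbf Q$ with errors $2/\sqrt K$.*

*Proof.* Condition on $\Xi_{<i}$, fix $g:\mathcal X\to[-1,1]$, and let $X_t=g(\mathbf P_t)$. From time $a_{i-1}$ onward, $X_t$ is a martingale in $[-1,1]$ that is independent of the remaining windows. The value $X_{a_i}$ is determined by $\Xi_{\le m}$, and $a_i\le b\le b_i$. Admissibility and Jensen's inequality therefore give
$$\mathbb E|g(\mathbf Q)-X_{a_i}|\le2\,\mathbb E|X_b-X_{a_i}|\le2\,\mathbb E|X_{b_i}-X_{a_i}|.$$
The increments of $X$ over the $K$ candidate windows are orthogonal, and $I_i$ is uniform among these windows. Hence
$$\mathbb E(X_{b_i}-X_{a_i})^2=\tfrac1K\,\mathbb E\big[X_{b_{i-1}}^2-X_{a_{i-1}}^2\big]\le\tfrac1K .$$
The lemma follows by Cauchy–Schwarz. ∎

### 3.2 A Family of Hard Distributions

Suppose that $\Delta\ge2$ and $K^m\Delta\le L$. Let $V_t$ be the level-$t$ ancestor of a uniformly random leaf, and let $\mathbf P_t$ be uniform on $V_t$. These distributions form a martingale as above.

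The node $V_a$ has $4A$ descendants at level $b$, where $A=2^{\Delta-2}$. Call them *blocks*, and number them $0,\dots,4A-1$ from left to right. Choose a *center* $u$ uniformly from $\{A,\dots,3A-1\}$, independently of everything else. Let $H=\sum_{t=1}^A1/t$, and note that $H\ge\Delta/2$.

The distribution $\mathbf Q^+$ picks $t\in\{1,\dots,A\}$ with probability $1/(tH)$ and returns a uniform point of block $u+t$. The distribution $\mathbf Q^-$ does the same with block $u-t$. Thus $\mathbf Q^-$ lies entirely to the left of $\mathbf Q^+$.

**Lemma 3.6.** *Both $\mathbf Q^+$ and $\mathbf Q^-$ are admissible. Moreover, conditioned on $\Xi_{\le m}$, every $g:[N]\to[-1,1]$ satisfies*
$$\mathbb E\,|g(\mathbf Q^+)-g(\mathbf Q^-)|\le12/\Delta .$$

*Proof.* Let $\gamma(w)$ be the mean of $g$ on block $w$, and set $\gamma(w)=0$ for all other integers $w$. By convexity, $|g(\mathbf Q^\pm)-c|$ is at most the average of $|\gamma(w)-c|$ under the weights that $\mathbf Q^\pm$ gives to the blocks. Averaged over $u$, each block has weight at most $1/(2A)$. The distribution $\mathbf P_b$ is uniform on a random block, each chosen with probability $1/(4A)$. This proves admissibility.

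Next,
$$g(\mathbf Q^+)-g(\mathbf Q^-)=\frac1H\sum_{t=1}^A\frac{\gamma(u+t)-\gamma(u-t)}t .$$
As a function of $u\in\mathbb Z$, the sum is a convolution of $\gamma$ whose Fourier multiplier has modulus $2|\sum_{t\le A}\sin(t\theta)/t|$. It is classical that $|\sum_{t\le A}\sin(t\theta)/t|\le\int_0^\pi\frac{\sin s}s\,ds<2$. By Parseval's identity, the convolution has squared $\ell_2$ norm at most $16\cdot4A$. Averaging over the $2A$ centers gives
$$\mathbb E\,(g(\mathbf Q^+)-g(\mathbf Q^-))^2\le32/H^2\le(12/\Delta)^2.\qquad∎$$

All our pan-private bounds take $m=n$, $K=(10n)^2$, and $\delta\le1/(100n)$. With tracking errors $2/\sqrt K$, Theorem 3.2 then gives
$$\mathbb E\,d_{TV}\big(M(\mathbf Q,\dots,\mathbf Q),\,M(\mathbf U_1,\dots,\mathbf U_n)\big)\le0.22.\tag{1}$$
We call the execution on $\mathbf U_1,\dots,\mathbf U_n$ the *reference run*.

## 4 Lower Bounds for Interior Points and Medians

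**Definition 4.1.** Let $\mathbf P$ be a distribution over $[N]$. A point $z$ is an *interior point* if it lies between the smallest and largest points in the support of $\mathbf P$, inclusive. It is an *approximate median* if $\mathbf P(x\le z)\ge0.4$ and $\mathbf P(x\ge z)\ge0.4$. An algorithm solves either problem if, for every $\mathbf P$, it returns such a point with probability at least $0.9$ from $n$ i.i.d. samples.

Every approximate median is an interior point.

**Theorem 4.2.** *If an $(\varepsilon,\delta)$-pan-private algorithm with $\delta\le1/(100n)$ solves the interior point problem, then $n=\Omega(\log\log N/\log\log\log N)$.*

*Proof.* Suppose that $L\ge2(10n)^{2n}$, and use the family of Section 3.2 with $\Delta=2$. By Lemmas 3.5 and 3.6, the bound (1) applies to both $\mathbf Q^+$ and $\mathbf Q^-$, with the same reference run. So the outputs on these two distributions are at expected distance at most $0.44$.

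No point is interior to both distributions, so correctness forces this distance to be at least $0.8$. This contradiction shows that $L<2(10n)^{2n}$, which is the claimed bound. ∎

In the shuffle model we move the reference once per round, and we use the Hilbert transform bound for the last round.

**Theorem 4.3.** *Let $\Pi$ be an $(\varepsilon,\delta)$-robustly private $r$-round protocol with $\delta\le1/(100n)$ and every $n_j\ge18\ln(20r)$. If $\Pi$ solves the approximate median problem, then*
$$n\ge\frac{(\log_2N)^{1/(2r-1)}}{80\,\varepsilon}.$$

*Proof.* Let $m=r-1$, $K=\lceil(20n\varepsilon)^2\rceil$, and $\Delta=\max\{2,\lceil40n\varepsilon\rceil\}$. Suppose that $L\ge K^{r-1}\Delta$, so that the family of Section 3.2 is defined.

Let $\mathbf E$ be uniform on $\{0,N-1\}$. An approximate median of $\bar{\mathbf Q}^\pm$ must be an interior point of $\mathbf Q^\pm$, because any other point has probability at most $1/4$ on one side. So the outputs of $\Pi$ on $\bar{\mathbf Q}^+$ and $\bar{\mathbf Q}^-$ are at distance at least $0.8$.

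Add a final stage $\Xi_r=u$ with $\mathbf U_r=\mathbf Q^-$. By Lemmas 3.5 and 3.6, the sequence $\mathbf U_1,\dots,\mathbf U_r$ tracks both $\mathbf Q^+$ and $\mathbf Q^-$ with error $2/\sqrt K$ in each of the first $r-1$ stages. In the last stage the errors are $12/\Delta$ and $0$, respectively. Applying Theorem 3.3 twice, the expected distance between the two outputs is at most
$$\frac{4n\varepsilon}{\sqrt K}+\frac{12n\varepsilon}\Delta+4n\delta+2\sum_je^{-n_j/18}\le0.2+0.3+0.04+0.1<0.8 .$$
This is a contradiction, so $L<K^{r-1}\Delta$.

If $n\varepsilon<1/20$, then $K=1$ and $\Delta=2$, which contradicts $L\ge2$. Otherwise $K\le(80n\varepsilon)^2$ and $\Delta\le80n\varepsilon$, so $L<(80n\varepsilon)^{2r-1}$. ∎

Since also $n\ge r$, such protocols need $\Omega(\log\log N/\log\log\log N)$ users no matter how many rounds they use.

## 5 Lower Bounds for Learning Thresholds

**Definition 5.1.** A *threshold* labels $x\in[N]$ by $+1$ if $x\ge z$ and by $-1$ otherwise. An algorithm *learns thresholds* if, given $n$ samples from any distribution labeled by a threshold, it returns with probability at least $0.9$ a function $h:[N]\to\{\pm1\}$ with error at most $1/4$. The function $h$ need not be a threshold.

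**Theorem 5.2.** *If an $(\varepsilon,\delta)$-pan-private algorithm with $\delta\le1/(100n)$ learns thresholds, then $n=\Omega(\log\log N/\log\log\log N)$.*

*Proof.* Suppose that $L\ge24(10n)^{2n}$, and use the family of Section 3.2 with $\Delta=24$. Let $\mathbf Q$ draw a uniform label $y\in\{\pm1\}$ and then draw $x\sim\mathbf Q^y$. These labels agree with a threshold in block $u$.

Give each $\mathbf U_i$ an independent uniform label. Apply Lemma 3.5 to $g(\cdot,+1)$ with $\mathbf Q^+$ and to $g(\cdot,-1)$ with $\mathbf Q^-$. Averaging the two bounds shows that the labeled sequence tracks $\mathbf Q$ with errors $2/\sqrt K$, so (1) holds.

The error of $h$ on $\mathbf Q$ equals $\frac12-\frac14(h(\mathbf Q^+)-h(\mathbf Q^-))$. In the reference run, $h$ is independent of $u$ given the stages. By Lemma 3.6 and Markov's inequality, its error is at most $1/4$ with probability at most $12/\Delta=1/2$. The real run therefore succeeds with probability at most $0.72$, a contradiction. ∎

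## 6 Lower Bounds for Gaussian Estimation

We begin with one dimension.

**Theorem 6.1.** *Let $M$ be $(\varepsilon,\delta)$-pan-private with $\delta\le1/(100n)$. Suppose that on samples from any $N(\mu,\sigma^2)$ with $|\mu|\le R$ and $1\le\sigma\le R$, it estimates $\mu$ to within $\sigma$ with probability at least $0.9$. Then $n=\Omega(\log\log R/\log\log\log R)$.*

*Proof.* Suppose that $\log_{10}R\ge K^n+1$, and take $\Delta=1$. Let $\sigma_t=10^{-t-1}R$ and $\mu_0=0$. Let the increments $\mu_t-\mu_{t-1}\sim N(0,\sigma_{t-1}^2-\sigma_t^2)$ be independent. Then $\mathbf P_t=N(\mu_t,\sigma_t^2)$ is a martingale with $V_t=\mu_t$. By Lemma 3.5, the bound (1) holds for $\mathbf Q=\mathbf P_b$.

We have $1\le\sigma_b\le R$, and Chebyshev's inequality gives $|\mu_b|\le R$ with probability at least $0.99$. So the real run succeeds with probability at least $0.89$.

Given the stages, $\mu_b$ is Gaussian with variance $99\sigma_b^2$ and is independent of the reference run. That run therefore succeeds with probability at most $2/\sqrt{198\pi}<0.1$, which contradicts (1). ∎

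The bound grows exponentially when the data lies near an unknown plane. For $w\in\mathbb R^2$, let $\mathbf P_w$ be the distribution of $(x,y)$, where $x\sim N(0,I_2)$ and $y\sim N(\langle w,x\rangle,\sigma^2)$.

**Theorem 6.2.** *Let $M$ be $(\varepsilon,\delta)$-pan-private with $\delta\le1/(100n)$. Suppose that on samples from any $\mathbf P_w$ with $\|w\|\le10$, it estimates $w$ to within $\sigma$ with probability at least $0.9$. Then $n=\Omega(\log(1/\sigma)/\log\log(1/\sigma))$ as $\sigma\to0$.*

*Proof.* Let $\Xi_1,\dots,\Xi_{n+1}\sim N(0,I_2)$ be independent, and set
$$w=\sum_{i=1}^{n+1}K^{-(i-1)}\Xi_i,\qquad\mathbf Q=\mathbf P_w,\qquad\mathbf U_i=\mathbb E[\mathbf P_w\mid\Xi_{\le i}].$$
We first show that $\mathbf U_1,\dots,\mathbf U_n$ tracks $\mathbf Q$.

Condition on $\Xi_{<i}$ and fix $g$ with values in $[-1,1]$. Averaging over the noise in $y$, write $G(w)=g(\mathbf P_w)=\mathbb E_x\,\bar g(x,\langle w,x\rangle)$, where $|\bar g|\le1$. Obtain $w'$ from $w$ by resampling $\Xi_{>i}$. Then $w$ and $w'$ are identically distributed isotropic Gaussians with correlation $\lambda\ge1-K^{-2}$, and
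$$\mathbb E\,(g(\mathbf Q)-g(\mathbf U_i))^2=\mathbb E\,G(w)^2-\mathbb E\,G(w)G(w').$$

Expand both terms using independent points $x,x'$, and let $\rho$ be the cosine of the angle between them. The Gaussian pairs $(\langle w,x\rangle,\langle w,x'\rangle)$ and $(\langle w,x\rangle,\langle w',x'\rangle)$ have the same marginals. Their correlations are $\rho$ and $\lambda\rho$.

Let $p_j$ and $q_j$ be the orthonormal Hermite coefficients of $\bar g(x,\cdot)$ and $\bar g(x',\cdot)$ under these marginals. Both sequences have $\ell_2$ norm at most $1$. So the contribution of $(x,x')$ to the difference is
$$\sum_jp_jq_j\rho^j(1-\lambda^j)\le\max_j|\rho|^j(1-\lambda^j)\le\min\Big\{1,\frac{K^{-2}}{1-|\rho|}\Big\},$$
where we used $1-\lambda^j\le j(1-\lambda)$ and $j|\rho|^j\le1/(1-|\rho|)$.

Now $|\rho|=\cos(\pi s/2)$ with $s$ uniform on $[0,1]$, and $1-\cos(\pi s/2)\ge s^2$. The average contribution is thus at most $\int_0^1\min\{1,(Ks)^{-2}\}\,ds\le2/K$. The tracking errors are at most $2/\sqrt K$, and (1) holds.

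Suppose that $\sigma\le K^{-n}$. The reference run is independent of $\Xi_{n+1}$, so it lands within $\sigma$ of $w$ with probability at most $(\sigma K^n)^2/2\le1/2$. Since $\mathbb E\|w\|^2\le3$, the real run does so with probability at least $0.9\cdot0.97$. This contradicts (1), so $1/\sigma<(10n)^{2n}$. ∎

Each of these $\mathbf P_w$ is a centered Gaussian with condition number $O(1/\sigma^2)$. If $\|w-w'\|>\sigma$, then $d_{TV}(\mathbf P_w,\mathbf P_{w'})$ is at least an absolute constant. Learning $\mathbf P_w$ to a small enough constant distance therefore determines $w$ to within $\sigma$. This gives the second part of Theorem 1.3.

## 7 Matching Upper Bounds

**Theorem 7.1.** *Let $0<\delta\le1/2$.*

1. *For every $r\ge1$, there is an $(\varepsilon,\delta)$-robustly private $r$-round protocol for approximate medians with*
$$n=O\Big(\frac{rL^{1/(2r-1)}}\varepsilon\log^2\frac{rL^{1/(2r-1)}}\delta\Big).$$
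2. *There are $(\varepsilon,\delta)$-pan-private algorithms for approximate medians and for learning thresholds with*
$$n=O\Big(\frac{\log L}\varepsilon\log^2\frac{\log L}\delta\Big).$$

Each batch of users runs the following subroutine, which we analyze in Appendix A.

**Lemma 7.2.** *Fix at most $J$ partitions of a finite domain, and let $\Lambda\ge\ln(4J/\delta)$. There is an $(\varepsilon,\delta)$-robustly private one-round protocol that returns $c_S-Z_S$ for every part $S$ of every partition. Here $c_S$ counts the records in $S$, and the $Z_S\ge0$ are i.i.d. with known mean and*
$$\mathrm{Var}\,Z_S=O(J\Lambda^2/\varepsilon^2),\qquad\Pr\big[Z_S>C\sqrt J\,\Lambda^{3/2}/\varepsilon\big]\le e^{-\Lambda}$$
*for an absolute constant $C$. Any adaptive sequence of calls on disjoint batches can also be implemented by an $(\varepsilon,\delta)$-pan-private algorithm.*

*Proof of Theorem 7.1.* Let $\mathbf P$ be the data distribution. Set
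$$\eta=1/80,\qquad B=\lceil L^{2/(2r-1)}\rceil,\qquad\Delta=\lceil L/B^{r-1}\rceil\le\lceil L^{1/(2r-1)}\rceil,$$
and let $\Lambda$ be a large constant multiple of $\log(rB/\delta)$. The first $r-1$ rounds compress the domain into *cells*, and the last round searches among the cells. If $r=1$, the cells are the single points. The algorithm aborts if it would exceed any of the size bounds below, so privacy always follows from Lemma 7.2.

**Querying levels.** To query $J=O(B)$ levels of the tree, apply Lemma 7.2 to a fresh batch of size $n'=O(\sqrt B\,\Lambda^{3/2}/\varepsilon)$. For each node $v$ at these levels, set $\hat p(v)=\max\{0,(c_v-Z_v)/n'\}$. We claim that with probability $1-1/(100r)$, every estimate is within $\eta$ of $\mathbf P(v)$.

By the Dvoretzky–Kiefer–Wolfowitz (DKW) inequality, we may assume that all intervals have empirical mass within $\eta/2$ of their true mass. At most $2J/\eta$ of the nodes have $\mathbf P(v)\ge\eta/2$, and a union bound gives $Z_v/n'\le\eta/2$ for all of them. Every other node has $0\le\hat p(v)\le\eta$, because the noise is one-sided. This proves the claim, and from now on we assume that all estimates are accurate.

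**Choosing the levels.** Level $0$ counts as queried, with $\hat p=1$ at the root. The first round queries at most $B$ levels, including $L$, that split $[0,L]$ into gaps of length at most $\lceil L/B\rceil$.

A gap $(t,t')$ between consecutive queried levels is *active* if some node $v$ at level $t$ satisfies
$$\hat p(v)-\max_w\hat p(w)>3\eta,$$
where $w$ ranges over the descendants of $v$ at level $t'$. Each of the rounds $2,\dots,r-1$ queries new levels that split every active gap into at most $B$ nearly equal gaps. Inactive gaps stay inactive, so in the end every active gap has length at most $\Delta$.

To count the active gaps, let $\Phi(t)=\sum_v\mathbf P(v)^2$, summed over the nodes at level $t$. This function is nonincreasing and takes values in $[0,1]$. For a node $v$ that makes a gap active,
$$\mathbf P(v)^2-\sum_w\mathbf P(w)^2\ge\mathbf P(v)\Big(\mathbf P(v)-\max_w\mathbf P(w)\Big)>\eta^2 .$$
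So $\Phi$ drops by more than $\eta^2$ across each active gap. There are at most $1/\eta^2$ active gaps at any time, and each round queries $O(B)$ levels.

**Forming the cells.** Call a node at a queried level *marked* if $\hat p(v)>2\eta$. Each level has at most $1/\eta$ marked nodes, and unmarked nodes at queried levels have mass at most $3\eta$.

Cut $[N]$ at both ends of every marked node. For every active gap $(t,t')$, also cut at both ends of every level-$t'$ descendant of a marked level-$t$ node. The resulting intervals are the cells, and there are $O(rB2^\Delta)$ of them.

We claim that every cell $I$ with more than one point has mass at most $8\eta$. Let $v$ be the deepest marked node containing $I$, and let $(t,t')$ be the gap below $v$.

- If the gap is active, then $I$ lies in a single level-$t'$ node. That node is unmarked, so $\mathbf P(I)\le3\eta$.
- If the gap is inactive, then the heaviest level-$t'$ descendant $w$ of $v$ satisfies $\mathbf P(v\setminus w)\le5\eta$. If $w$ is marked, then $I\subseteq v\setminus w$. If not, then $\mathbf P(v)\le8\eta$.

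This proves the claim.

**The last round.** Pad with empty cells and build a binary tree over the cells, of depth $D\le\Delta+O(\Lambda)$. Apply Lemma 7.2 to its $D$ levels with a batch of size $O((\Delta+\Lambda)\Lambda/\varepsilon)$. Add back the mean of the noise and divide by the batch size.

Walk down from the root. At each node, estimate the mass to the left of its midpoint. To do so, add the estimate for its left child to the estimates for the left siblings of the nodes visited so far. If the result is within $2\eta$ of $1/2$, return the first point to the right of the midpoint. Otherwise go left if the result exceeds $1/2$, and go right if it does not. At a leaf, return any point of that cell.

Consider the path obtained by comparing the exact masses with $1/2$, going left on ties. It does not depend on the last batch. Along this path, the noise in the $j$-th estimate has the form $\sum_{i<j}s_iY_i+Y_j$, with fixed $s_i\in\{0,1\}$ and independent centered $Y_i$. Before normalization, each $Y_i$ has variance $O(D\Lambda^2/\varepsilon^2)$. By Kolmogorov's and Chebyshev's inequalities, all these sums are $O(D\Lambda/\varepsilon)$ with probability $0.99$. Together with the DKW inequality, this shows that all estimates on the path are within $\eta$ of the truth with probability $0.98$.

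In that event, the algorithm follows the path until it stops. If it stops early, the mass to the left of its output is within $3\eta$ of $1/2$. If it reaches a leaf, that cell contains an exact median, and it is either a single point or has mass at most $8\eta=0.1$. In both cases the output is an approximate median. Adding up the batch sizes proves part 1.

**Pan-privacy.** Take $r=\lceil\log_2L\rceil+1$, so that $B=2$ and $\Delta=1$. The pan-private implementation in Lemma 7.2 gives part 2 for medians.

To learn thresholds, form the $O(r)$ cells in the same way, ignoring the labels. Some threshold at a cell boundary has error at most $8\eta$. Apply Lemma 7.2 to the single partition into (cell, label) pairs, with a batch of size $O(\sqrt r\,\Lambda/\varepsilon)$, and center the noise. By the Kolmogorov and DKW inequalities, prefix and suffix sums estimate the error of every boundary threshold to within $\eta$ with probability $0.98$. The threshold with the smallest estimate then has error at most $10\eta<1/4$. ∎

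Theorem 7.1 also matches Theorem 6.1. Clip each sample to $[-2R,2R]$ and round it to a multiple of $1/4$, which gives a domain of size $O(R)$. The $0.4$ and $0.6$ quantiles of $N(\mu,\sigma^2)$ are within $0.26\sigma$ of $\mu$. An approximate median of the rounded data is therefore within $0.26\sigma+1/4\le\sigma$ of $\mu$.

## A Proof of Lemma 7.2

Set $k=\lceil5\Lambda\rceil$ and $\theta=\varepsilon/(50\sqrt{J\Lambda})$. For real $s>0$, let $\mathrm{NB}(s)$ be the distribution on the nonnegative integers with mass proportional to $\binom{j+s-1}je^{-\theta j}$. The parameter $s$ adds under convolution. A variable $G\sim\mathrm{NB}(1)$ is geometric and satisfies
$$\mathbb E\,e^{-\theta G}=\frac1{1+e^{-\theta}},\qquad\mathbb E\,e^{\theta G/2}\le2,\qquad\mathrm{Var}\,G\le\theta^{-2}.$$

**The noise.** Under $\mathrm{NB}(k)$, the ratio of the masses at $j$ and $j-1$ is $e^{-\theta}(1+(k-1)/j)$. This ratio is always at least $e^{-\theta}$, and it is at most $e^{9\theta}$ when $j\ge k/(10\theta)$. By a Chernoff bound, a value below $k/(10\theta)$ has probability at most $(e^{0.1}/(1+e^{-\theta}))^k\le e^{-k/5}$. So adding $\mathrm{NB}(k)$ to a count that changes by at most one is $(9\theta,e^{-\Lambda})$-differentially private.

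Changing a record changes at most $2J$ counts, each by one. The advanced composition theorem [DRV10] states that $q$ mechanisms, each $(\varepsilon_0,\delta_0)$-private, are together
$$\big(\varepsilon_0\sqrt{2q\ln(1/\delta')}+q\varepsilon_0(e^{\varepsilon_0}-1),\ q\delta_0+\delta'\big)\text{-private}.$$
Taking $q=2J$ and $\delta'=\delta/2$ shows that adding independent $\mathrm{NB}(k)$ noise to all the counts is $(\varepsilon,\delta)$-differentially private.

Both implementations have total noise $Z_S\sim\mathrm{NB}(3k)$. Its variance is at most $3k/\theta^2$, and
$$\Pr[Z_S>12k/\theta]\le2^{3k}e^{-6k}\le e^{-\Lambda}.$$
These are the stated bounds.

**The shuffle protocol.** Let the batch have $n'$ users. For each part $S$, a user sends one message labeled $S$ if their record is *not* in $S$. The user also sends $\mathrm{NB}(3k/n')$ further messages with that label.

The permuted messages reveal only how often each label occurs. Any $n'/3$ or more users contribute $\mathrm{NB}(k)$ noise, plus further independent noise, to each of these counts. Hence the protocol is robustly private. Subtracting the total count for $S$ from $n'$ gives $c_S-Z_S$.

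**The pan-private algorithm.** The state holds the results of the earlier batches and one counter for each current part $S$. The counter starts at an $\mathrm{NB}(k)$ value and increases by one for each record outside $S$. It receives independent $\mathrm{NB}(2k)$ noise when the batch ends.

Fix a record $x_i$. If the intrusion comes before step $i$, then the observed state is independent of $x_i$. Conditioned on that state, the closing noise makes the result of the batch containing $x_i$ private, and the output depends on $x_i$ only through that result.

If the intrusion comes at step $i$ or later, then the opening noise makes $S_i$ private. Everything the attacker sees is a post-processing of $S_i$. In both cases the attacker's view is $(\varepsilon,\delta)$-differentially private. ∎
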